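\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\ma}{\mathsf a}
\newcommand{\mc}{\mathsf c}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Scattering networks\\ with applications to the two-point function of the Lloyd model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

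\begin{abstract}
In the metallic phase, the two-point function of a random Schr\"odinger operator is expected to decay like the Coulomb potential. We prove this for the Lloyd model on $\Z^d$, $d\ge3$, at fixed small disorder and for an interval of energies. At all large distances, $\E|G(0,x;E+i\eta)|^2$ agrees with the ladder approximation $A|x|^{2-d}$ up to a small relative error, where $\eta$ may be any sufficiently high negative power of $|x|$. At real energies, the Green's function has the same decay and is approximately Gaussian after normalization. As consequences, the spectrum in this interval is purely absolutely continuous and the mean square displacement is of order $t$ for all large times. The proof represents the disorder by terminals of an electrical network and rests on an approximate conservation law for this network.
\end{abstract}

\section{Introduction}

Anderson's tight binding model \cite{And} is believed to describe a metal when $d\ge3$ and the disorder is weak. We study the \emph{Lloyd model}
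\[
H=-\Delta+\lambda V\quad\text{on }\ell^2(\Z^d),\qquad G(x,y;z)=\la\delta_x,(H-z)^{-1}\delta_y\ra ,
\]
where $-\Delta$ has spectrum $[0,4d]$ and the $V_x$ are independent standard Cauchy variables. The average $\E G(x,y;z)$ is the free resolvent at $z+i\lambda$ \cite{Llo}. It decays exponentially at every energy and does not distinguish metals from insulators. This distinction is carried by the two-point function $\E|G(x,y;E+i\eta)|^2$. In a metal it should decay like $|x-y|^{2-d}$ for small $\eta$. In the supersymmetric formulation, this is the propagator of the Goldstone mode.

Disertori and Lager \cite{DL} derived a supersymmetric representation of the two-point function that is valid for Cauchy disorder, and proposed its analysis at weak disorder as a goal. That approach has so far led to results on the density of states \cite{DL,DFS}. A quasi-diffusive phase is known for the $H^{2|2}$ sigma model \cite{DSZ}. For the Anderson model, diffusion has been derived up to times that are a fixed power of $1/\lambda$ \cite{ESY,BDH}. A recent preprint \cite{OAI} gives absolutely continuous spectrum at fixed weak disorder for uniformly distributed potentials. It proceeds through positivity of the diagonal entries of $\im G$ and leaves the diffusion problem of \cite{Sim} open. We know of no previous proof of the law $|x-y|^{2-d}$ at fixed disorder and unbounded distance for a random Schr\"odinger operator on $\Z^d$.

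Our starting point is an exact identity. Fix a real energy $E$. A \emph{configuration} is a function $\omega:\Z^d\to\{\im\ge0\}$ that equals $i\lambda$ outside a finite set. We call $b_x=\im\omega_x$ the \emph{height} of $x$, and $T=\{b>0\}$ the set of \emph{terminals}. Put
\[
G=(-\Delta-E-\omega)^{-1},\qquad S=1+2i\,b^{1/2}Gb^{1/2}\quad\text{on }\ell^2(T).
\]
Since $\im G=G^*bG$, the matrix $S$ is symmetric and unitary. Define conductances $c_{xy}=|S_{xy}|^2$ for $x\ne y$, with $c_{xx}=0$, and set
\[
c_x(A)=\sum_{y\in A}c_{xy},\quad a_x=c_x(T)=1-|S_{xx}|^2,\quad
\cE(f)=\tfrac12\sum_{x,y}c_{xy}(f_x-f_y)^2=\la f,(\ma-\mc)f\ra .
\]
The image of a nonzero finitely supported vector under $-\Delta-E-\omega$ has at least two nonzero entries. This shows that $G$ exists and that $a_x>0$. For $T'\subset T$, the \emph{trace} $\cE_{T'}(f)$ is the minimum of $\cE$ over the extensions of $f$ from $T'$ to $T$. To \emph{close} a terminal $j$ is to replace $\omega_j$ by the point $v_j$ where a Brownian motion from $\omega_j$ hits the real axis. Closing all sites of $\omega\equiv i\lambda$ gives $H-E$, with $\lambda V=-v$.

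\begin{lemma}\label{key}
The phases $\theta_j=(v_j-\omega_j)/(v_j-\bar\omega_j)$ are independent and uniform. Closing a finite set $A$ gives, with $\cT_A=(\theta^{-1}-S_{AA})^{-1}$,
\begin{gather}
G'=G+2iGb^{1/2}\cT_Ab^{1/2}G,\qquad S'=S+S\cT_AS\ \text{ on }T\setminus A,\label{close}\\
\E\sum_{y\notin A}|S'_{xy}-S_{xy}|^2=c_x(A)\quad(x\notin A),\qquad \E\|\cT_A\|^{1/2}\le C|A|^2.\label{weg}
\end{gather}
For $A=\{j\}$, the number $w=\cT_A$ satisfies $\frac12\le|w|\le2/a_j$, $\E w=\E w^2=0$ and $\E|w|^2=1/a_j$. Moreover
\begin{equation}\label{star}
\cE'=\cE_{T\setminus j}+\delta_j,\qquad \E\delta_j=0,\qquad |\delta_j(f,\phi)|\le 8a_j^{-1}e_j(f)^{1/2}e_j(\phi)^{1/2},
\end{equation}
where $e_j(f)=\min_t\sum_xc_{jx}(f_x-t)^2$. Note that $\sum_je_j\le2\cE$.
\end{lemma}

\begin{proof}
Eq.~\eqref{close} is the resolvent identity, and the moments of $w$ follow from $w=\sum_{n\ge0}\theta_j^{n+1}S_{jj}^n$. Thus $\E S'=S$, and unitarity gives the first identity in \eqref{weg}. For a unit vector $\xi$, the function $\la\xi,(1-\theta S_{AA})^{-1}\xi\ra$ is holomorphic in the polydisc, has positive real part and equals $1$ at the origin. Its moment of order $\frac12$ is therefore at most $\sqrt2$, and polarization gives the second bound.

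Finally, $\E|S'_{xy}|^2=|S_{xy}|^2+c_{xj}c_{jy}/a_j$, which is the star--mesh formula for $\cE_{T\setminus j}$. With $u=S_{\cdot j}$, the remainder is
\[
\delta_j(f,\phi)=-2\re\big(w\,(uf)^t\bar S(u\phi)\big)-(|w|^2-a_j^{-1})(\mc f)_j(\mc\phi)_j .
\]
It vanishes on constants, so the Cauchy--Schwarz inequality gives \eqref{star}.
\end{proof}

\begin{rem}
The star--mesh formula is the known equivalence between phase averaging and a single-channel voltage probe \cite{FSPB}. A Brownian interpolation of the Lloyd model is studied in \cite{Sab}.
\end{rem}

We show that the errors $\delta_j$ remain small while all terminals are closed. The organization of this step is the one found in \cite{OAI}: local trials that can be undone, later removal of failed clusters, and control through fourth moments of rows and a Ward Laplacian (for the latter see also \cite{BDH}). We use no result of that paper, and the Cauchy tails require a different initial step. The passage from network estimates to individual off-diagonal entries of $G$ appears to be new.

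\paragraph{Overview of this article.}
Section~\ref{s2} contains the results. In Section~\ref{s3} we construct networks with arbitrarily sparse terminals. Section~\ref{s4} proves the conservation law and applies it to the Lloyd model. The free resolvent and the initial step are treated in Appendix~\ref{app}.

\section{Main results}\label{s2}

\subsection{The two-point function}

Fix $d\ge3$ and a nondegenerate compact interval $I\subset(0,2)$. For $E\in I$ let $G^0(x)=(-\Delta-E-i\lambda)^{-1}(0,x)$ and
\[
m=\im G^0(0),\qquad \sigma=\frac{2\lambda^2}{d}\sum_x|x|^2|G^0(x)|^2,\qquad g(x)=\frac{c_d}{\sigma|x|^{d-2}},
\]
where $c_d|x|^{2-d}$ is the fundamental solution of $-\Delta$ on $\mathbb R^d$. Thus $m/\pi\asymp1$ is the density of states and $\sigma\asymp1/\lambda$ is the Drude conductivity. The sum of the ladder diagrams is asymptotic to $4m^2g(x)$.

\begin{theo}[Two-point function]\label{T1}
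For every $\varepsilon\in(0,\frac1{10})$ there is $\lambda_0>0$ such that the following holds for each $0<\lambda<\lambda_0$ and each $Q<\infty$.
\begin{enumerate}
\item[(i)] For all $E\in I$, $|x|\ge x_0(\lambda,Q)$ and $\eta\ge|x|^{-Q}$,
\[
\E|G(0,x;E+i\eta)|^2\le(1+\varepsilon)\,4m^2g(x).
\]
\item[(ii)] For almost every $E\in I$, all $|x|\ge x_1(\lambda,E)$ and $0<\eta\le|x|^{-15d}$,
\[
\E|G(0,x;E+i\eta)|^2\ge(1-\varepsilon)\,4m^2g(x).
\]
\end{enumerate}
\end{theo}

\begin{proof}[Idea of the proof]
The wave emitted at a site deposits a measure on the terminals. We first close two disjoint balls of radius comparable to $|x|$, centred at $0$ and $x$. Then $G_{0x}$ is still negligible, while both measures have electrostatic energy of order $|x|^{2-d}$. As the other terminals are closed, $G_{0x}$ is a martingale. A conservation law identifies its quadratic variation with the mutual energy of the two measures. See Section~\ref{s4}.
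\end{proof}

\subsection{Real energies and transport}

\begin{theo}\label{T2}
Let $\varepsilon,\lambda$ be as above. Almost surely, $I$ lies in the spectrum of $H$ and the spectrum there is purely absolutely continuous. For almost every $E\in I$, we have $\Phi_x:=\im G(x,x;E+i0)>0$ almost surely, and for large $|x|$ the law of
\[
\frac{G(0,x;E+i0)}{\big(4\,\Phi_0\Phi_x\,g(x)\big)^{1/2}}
\]
is within L\'evy--Prokhorov distance $\varepsilon$ of the standard complex Gaussian law. For each $0<s<1$,
\[
\E|G(0,x;E+i0)|^s\asymp|x|^{-s(d-2)/2}\qquad(|x|\to\infty).
\]
\end{theo}

At large $|E|$ these fractional moments decay exponentially and the spectrum is pure point \cite{AM}. Hence the Lloyd model has an Anderson transition.

\begin{cor}\label{C}
For small $\lambda>0$, the mean square displacement $M(t)=\E\sum_x|x|^2|\la\delta_x,e^{-itH}\delta_0\ra|^2$ satisfies $ct/\lambda\le M(t)\le Ct/\lambda$ for all $t\ge t_0(\lambda)$, with $c,C>0$ depending only on $d$.
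\end{cor}

\begin{rem}
The threshold $\lambda_0$ does not depend on $Q$. We do not prove that the second moment stays bounded as $\eta\to0$ at fixed $x$, which would require tail estimates for very narrow resonances. Nor do we prove that the ratio in Theorem~\ref{T1} converges.
\end{rem}

\section{Scattering networks}\label{s3}

Fix $E\in I$. Constants $c,C$ depend on $d$ and $I$, and $o_\lambda(1)$ tends to zero as $\lambda\to0$, uniformly in all other parameters. Put
\[
R_0=\lambda^{-1-1/(4d)}=e^{K_0^2},\qquad\beta=K_0^{-100},\qquad K_{i+1}=K_i^3 .
\]
During \emph{epoch} $i$ we write $K=K_i$, $L=\exp(K^{4/5})$ and $n=\exp(K^{3/4})$. The notation $X\prec Y$ means $|X|\le L^CY$; in particular $\beta^{-1}\prec1$. An event holds \emph{w.o.p.} if it fails with probability at most $\exp(-L^q)$, where $q$ is any fixed number and the exponents in $\prec$ may depend on $q$. We use Freedman's inequality and its matrix version \cite{Tro} in the following form: a martingale of dimension at most $e^L$, with jumps $\prec Y$ and predictable quadratic variation $\prec Y^2$, stays $\prec Y$ w.o.p.

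Let $\|J\|_R$ be the largest row or column sum of $|J_{xy}|\exp\sqrt{|x-y|/R}$. This norm is submultiplicative.

\subsection{The initial network}

Attach to each site an independent Brownian motion from $i\lambda$. Let $\zeta_x$ be its exit point from the strip $0<\im z<\beta$, and $v_x$ its hitting point of the real axis. A \emph{trial} inspects some of these variables and proposes a new configuration. If the trial is rejected, the configuration stays unchanged. All trials take place in a large finite cube $\Lambda$. Write $\la x\ra=1+|x|$ and $\Psi_s(x)=\la x\ra^{(1-d)/2}\la\lambda x\ra^{-s}$. A terminal is \emph{isolated} if no other terminal lies within distance $e^{2K_0}$.

\begin{prop}\label{init}
A finite sequence of trials produces a configuration with $\omega_x\in\{i\lambda,\zeta_x,v_x\}$, in which the phases of isolated terminals have not been inspected. Properties (a) and (b) hold for every outcome.
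\begin{enumerate}
\item[(a)] $\|G\|_{R_0}\le\lambda^{-C}$, and $|G_{xy}-G^0(x-y)|\le2\beta^{1/4}\Psi_{4d}(x-y)$ for terminals $x,y$.
\item[(b)] $|\sum_{y\in q}(b_y-\lambda)|\le\beta\lambda^{1-d}$ for cubes $q$ of side at most $2/\lambda$. For all $x$ and $r\le1/\lambda$, $\sum_{|y-x|\le r}b_y\la x-y\ra^{1-d}\le C(\lambda r+\beta^{1/2})$.
\item[(c)] Let $\operatorname{dist}(x,\Lambda^c)\ge R_0^2$. At most $\exp(K_0^{3/4})$ non-isolated terminals lie within $R_0e^{K_0}$ of $x$, outside an event of probability $e^{-K_0^{19}}$ determined by the variables within $R_0^2$ of $x$.
\end{enumerate}
\end{prop}

The proof is in Appendix~\ref{app}. Let $\cE^0=\ma^0-\mc^0$ be the form of this configuration. Tile $\Z^d$ by cells $q$ of side $\lceil1/\lambda\rceil$. For finitely supported $f$, let $f_q$ be the $b$-weighted mean on $q$ and put
\[
N(f)=\sum_q\sum_{x\in q}b_x(f_x-f_q)^2+\lambda^{1-d}\sum_{q\sim q'}(f_q-f_{q'})^2 .
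\]
For a function on a smaller set of terminals, $N$ denotes the trace of this form.

Let $k\ge0$ be a symmetric kernel with row sums at most $\delta b_x$, whose sums over pairs of cells are at most $\delta\lambda^{1-d}\la q-q'\ra^{-d-3}$. Passing through cell means gives
\begin{equation}\label{kern}
\sum k_{xy}(f_x-f_y)^2\le C\delta N(f).
\end{equation}
Hence $a^0_x\le Cb_x$ and $\cE^0\le CN$. By Lemma~\ref{free}, $c^0_{xy}\ge c\lambda^{d-1}b_xb_y$ for $x,y$ in equal or adjacent cells, unless $|x-y|\le C$. The excluded pairs are harmless by \eqref{kern}, so $\cE^0\asymp N$.

If $0\le p_x\le\gamma b_x$, H\"older's inequality and the Sobolev embedding into $\ell^6$ on the lattice of cells give
\begin{equation}\label{sob}
\sum_xp_xf_x^2\le C\big(\gamma+\gamma^{1/3}\|p\|_1^{2/3}\big)N(f).
\end{equation}

A \emph{state} consists of a configuration, obtained from the initial one by closing terminals, and a finite set $\cA$ of \emph{active} terminals. Active terminals have height $\beta$ and uninspected phases. The other terminals are \emph{frozen}. We shall maintain four conditions:
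\begin{enumerate}
\item[(A1)] $\|G1_T\|_R\le e^{L^2}$ and $\|G\|_R\le e^{3L^2}$;
\item[(A2)] $e^{-\beta}\cE^0_T\le\cE\le e^{\beta}\cE^0_T$;
\item[(A3)] $\cA$ is $h^{-2}$-separated, and $h_x(\cA)\le h$ for $x\in\cA$, where $h_x(Y)=\sum_{y\in Y}c_{xy}^2$;
\item[(A4)] $|G_{xy}|^2\le\gamma$ for $x\in T$, $y\in\cA$, $x\ne y$.
\end{enumerate}
We always have $R_0\le R\le e^{K^6}$, $e^{-K^6}\le h\le\gamma^3$ and $\gamma\le e^{-cK}$. By (A2) and \eqref{sob}, $a_x\asymp b_x$. Let $\Gamma=(\ma-\mc)^{-1}$ be the Green's function of the network, and $\|p\|_\Gamma^2=\la p,\Gamma p\ra$.

\begin{lemma}\label{nash}
Assume (A2), possibly with $2\beta$ in place of $\beta$.
\begin{enumerate}
\item[(i)] If $f\ge0$ is supported on an $r$-separated set of terminals of height $\beta$, and $\|f\|_1\le1$, then $\la f,\mc f\ra\le C\beta^{3/2}\|f\|_2^2+C/r$.
\item[(ii)] If $p,p'\ge0$ have supports at distance at least $r_0(\lambda)$, then
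\[
\Big|\la p,\Gamma p'\ra-\sum p_xp'_y\,g(x-y)\Big|\le o_\lambda(1)\|p\|_\Gamma\|p'\|_\Gamma .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Extend $f$ by zero, and let $\tilde f$ be its minimizing extension for $\cE^0$. Then $N(\tilde f)\le C\beta\|f\|_2^2$ and
\[
\cE^0(\tilde f)\ge2\cE^0(\tilde f,f)-\cE^0(f)\ge\la f,\ma^0f\ra-2\la\tilde f,p\ra,\qquad p=\mc^0f.
\]
Since $a_x\le e^{2\beta}a_x^0$, we get $\la f,\mc f\ra\le C\beta^2\|f\|_2^2+2|\la\tilde f,p\ra|$. The squared norm of $p$ dual to $N$ is at most
\[
C\sum_x\frac{p_x^2}{b_x}+C\lambda^{d-1}\sum_{q,q'}\frac{p(q)p(q')}{\la q-q'\ra^{d-2}}\le C\beta^2\sum_{x,y}\frac{f_xf_y}{\la x-y\ra}\le C\beta^2(\|f\|_2^2+1/r),
\]
by Proposition~\ref{init}(a),(b). This proves (i).

(ii) Fix a small $\delta$ and tile $\Z^d$ by cubes of side $\lfloor\delta/\lambda\rfloor$. In $c^0_{xy}=4b_xb_y|G_{xy}|^2$ make two changes. First, rescale $b$ to have mean exactly $\lambda$ on each cube. Second, replace $|G_{xy}|^2$ by $|G^0(z)|^21\{\delta^{1/2}\le\lambda|z|\le1/\delta\}$, where $z$ is the difference of the centres of the two cubes. By Lemma~\ref{free}, Proposition~\ref{init} and \eqref{kern}, the form changes by a factor that tends to $1$ when $\lambda\to0$ and then $\delta\to0$.

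The new form is a multiple of the sum of the variances within cubes, plus a translation invariant form of finite range in the cube means. Between distinct cubes, its Green's function is therefore that of a symmetric random walk. By \cite[Theorem 4.3.1]{LL}, it is asymptotic to $g$, up to a factor that again tends to $1$. Taking a trace restricts the Green's function, so (ii) follows from (A2) and polarization.
\end{proof}

\subsection{Gluing local trials}

In the next lemma, a kernel is \emph{negligible} if $\|\cdot\|_{LD}\le e^{-L}$. Later we use this word for any error of size $e^{-cL}$.

\begin{lemma}\label{glue}
Assume (A1) and (A2). Let $RL^{10}\le D\le e^{K^9}$ and $RL^5\le R'\le LD$. Consider finitely many sets $A_\alpha\subset T$ with diameters at most $LD$, mutual distances at least $D/2$, and $\|\cT_{A_\alpha}\|_{R'}\le e^{2L}$. Close all of them.
\begin{enumerate}
\item[(i)] $\|G'1_{T'}\|_{R'}\le e^{4L}\|G1_T\|_R$ and $\|G'\|_{R'}\le\|G\|_R+e^{3L}\|G1_T\|_R^2$.
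\item[(ii)] Up to a negligible kernel, $G'-G$ is the sum of the changes caused by the individual $A_\alpha$, each restricted to pairs of sites within $D/5$ of $A_\alpha$.
\item[(iii)] Suppose that closing any single $A_\alpha$ gives $|\cE'(f)-\cE_{T'}(f)|\le\delta N(f)$ for $f$ supported within $CLD$ of $A_\alpha$. Then closing all gives $|\cE'-\cE_{T'}|\prec(\delta+e^{-L/2})N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A1) and $|S_{xy}|\le1$, we have $\|S\|_{R'}\le e^{L/2}$. The entries of $G$ and $S$ at distance more than $D/5$ have norm at most $e^{-L^4}$ at range $R'$. A Neumann series gives $\|\cT_A-\bigoplus\cT_{A_\alpha}\|_{R'}\le e^{-L^3}$ for the union $A$. Now \eqref{close} proves (i) and (ii).

The trace has matrix $J-J(J_{AA})^{-1}J$ with $J=\ma-\mc$. By \eqref{sob}, $\|(J_{A_\alpha A_\alpha})^{-1}\|_{LD}\le e^L$, so the same expansion applies to it. Thus the conductances of $\cE'-\cE_{T'}$ are the sum of the individual ones, restricted as in (ii), plus a negligible kernel. By \eqref{kern}, negligible kernels contribute at most $e^{-L/2}N$.

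Each restricted form depends only on differences of $f$ near $A_\alpha$. There we may replace $f$ by $\chi(f-\bar f)$, where $\bar f$ is a local mean and $\chi$ is a cutoff at scale $LD$ that is constant on cells. By Poincar\'e's inequality, $N(\chi(f-\bar f))$ is at most $C$ times the part of $N(f)$ in a cube of side $CLD$. These cubes overlap $\prec1$ times.
\end{proof}

\subsection{Thinning the active terminals}

\begin{lemma}\label{select}
Under (A1)--(A3), there is $\cD\subset\cA$ such that $\cA'=\cA\setminus\cD$ is $4h^{-2}$-separated, $h_x(\cA')\le h/4$ on $\cA'$, and $c_x(T\setminus\cD)\ge c\beta$ on $\cD$.
\end{lemma}

\begin{proof}
On $\cA$ put $W_{xy}=h^{-1}c_{xy}^21\{|x-y|\le RL^{10}\}+1\{0<|x-y|<4h^{-2}\}$. Its row sums are at most some $C_0=C_0(d)$. Take independent Bernoulli variables $\xi_y$ with mean $\rho=1/(20C_0)$, and let $\cA'=\{y:\xi_y=1,\ (W\xi)_y\le\frac15\}$. The first two properties hold for every $\xi$. Moreover
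\[
c_x(\cA')\ge\sum_{y\in\cA,\ |y-x|\le RL^{10}}c_{xy}\,\xi_y\big(1-5(W\xi)_y\big).
\]
The right side has mean at least $\frac34\rho\,c_x(\cA)$, up to a negligible error. The sum of the squared influences of the $\xi_y$ is at most $Ch$. By McDiarmid's inequality, a deviation $h^{1/4}$ has probability at most $\exp(-ch^{-1/2})$. Each such event depends on at most $e^{K^7}$ others. The Lov\'asz local lemma gives a $\xi$ that avoids all of them.
\end{proof}

When $j$ is closed, the columns of $S$ and of $b^{1/2}G$ evolve by the linear rule
\begin{equation}\label{lin}
u'_z=u_z+wS_{zj}u_j\qquad(z\ne j).
\end{equation}
Let $S^\circ$ be the off-diagonal part of $S$, so that $\|S^\circ\|\le2$.

\begin{lemma}\label{four}
Let $A\subset\cU\subset T$, with $a_j\ge c\beta$ and $c_{jz}\le\kappa$ for $j\in A$, $z\in\cU$. Let $u\in\ell^2(\cU)$, $p=|u|^2$ and $0\le t_z\le1$. Put $X_j=\sum_{z\ne j}t_z(|u_z'|^4-|u_z|^4)$. Then
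\begin{gather*}
\sum_{j\in A}\big|\E X_j-4a_j^{-1}p_j(\mc(tp))_j\big|\prec\kappa^{1/2}\|p\|_2^2,\\
\sum_{j\in A}\Big(\sup_{\theta_j}X_j^2+p_j|(S^\circ(tp\bar u))_j|^2\Big)\prec\kappa^{1/2}\|p\|_2^4 .
\end{gather*}
\end{lemma}

\begin{proof}
Expand in $w$. The linear term has mean zero, and the quadratic term has the stated mean. The cubic and quartic terms sum to $\prec\kappa^{1/2}\sum_{j,z}c_{jz}(|u_j|^3|u_z|+|u_j|^4)$, which proves the first bound.

By Riesz--Thorin, $\|S^\circ_{A\cU}\|_{4/3\to4}^2\le2\kappa^{1/2}$. With H\"older's inequality this bounds the sum of $p_j|(S^\circ(tp\bar u))_j|^2$, and hence the squares of the linear terms. The remaining terms are $\prec p_j(\mc p)_j+\kappa p_j^2$. Their maximum is $\prec\kappa^{1/2}\|p\|_2^2$ and their sum is $\prec\|p\|_2^2$.
\end{proof}

\begin{lemma}\label{thin}
Assume (A1)--(A4), allowing $h_x(\cA)\le2h$. Let $\cD\subset\cA$ satisfy $c_x(T\setminus\cD)\ge c\beta$ on $\cD$. Close a set $A\subset\cD$ of diameter at most $e^{K^8}$. Then (a) and (b) hold w.o.p.
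\begin{enumerate}
\item[(a)] For active $x$, the sums $h_x(\cA)$ and $h_x(\cA\setminus\cD)$ increase by at most $o_\lambda(1)h$, and $c_x(T\setminus\cD)$ decreases by $\prec h^{1/4}$. The entries $G_{xy}$ in (A4) change by $\prec h^{1/4}$.
\item[(b)] $|\cE'-\cE_{T\setminus A}|\prec\gamma^{1/6}N$.
\item[(c)] If $\operatorname{diam}A\le d\,\Xi R$ with $L^{100}\le\Xi\prec1$, then $\|\cT_A\|_{\Xi^{3/4}R}\le e^{2L}$ with probability at least $1-e^{-L/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Close the points of $A$ at independent exponential times of rate one, and let $A_t$ be the set still open at time $t$. W.o.p.\ this takes time $\prec1$. By \eqref{weg}, w.o.p.\ also $\log\|\cT_U\|\le L^C$ for every intermediate closed set $U$. Apply Lemma~\ref{glue} to the single set $U$, with a power of $L$ in place of $L$. It shows that we need only follow rows, entries and test functions within distance $e^{2K^8}$ of $A$.

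Stop when one of the constants in (A2)--(A4), or in the flux condition, has deteriorated by a factor two. The estimates below hold up to and including that time, so w.o.p.\ it is never reached. Between active terminals we have $c_{xy}\le2h^{1/2}$.

\emph{The form.} By transitivity of traces, the current form is the trace of $\cE+\sum\delta_j$. By (A4) and \eqref{sob},
\begin{equation}\label{small}
e_j(f)\le\sum_xc_{jx}f_x^2\prec\gamma^{1/3}N(f).
\end{equation}
Regard forms as operators for the inner product $N$. By \eqref{star}, $\|\delta_j\|\prec\gamma^{1/3}$ and $\delta_j^2\prec\gamma^{1/3}e_j$. Since $\sum_je_j\le CN$, the matrix Freedman inequality gives (b).

\emph{Entries and fluxes.} The martingale $G_{xy}$ has jumps $wG_{xj}S_{jy}$. Their squares sum over $j\ne x,y$ to $\prec h^{1/2}a_x/b_x\prec h^{1/2}$. For active $x$ and a set $Y$, the jump of $c_x(Y)$ is
\[
\prec|S_{xj}|\,\big|(S^\circ1_Y\overline{S^\circ})_{jx}\big|+c_{xj},
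\]
and the squares again sum to $\prec h^{1/2}$. The drift of $c_x(T\setminus\cD)$ is nonnegative. The drift of $c_x(A_t)$ equals $-\sum_{j\in A_t}c_{xj}c_j(T\setminus A_t)/a_j\le-c\,c_x(A_t)$. This proves the claims on entries and fluxes, and also
\[
c_x(A_t)\le C\beta e^{-ct}+L^Ch^{1/4}.
\]

\emph{Fourth moments.} Apply Lemma~\ref{four} to row $x$ of $S^\circ$ on $\cA$, with $\kappa=2h^{1/2}$. The disappearance of a column can only decrease $h_x$. The other increments have martingale part $\prec h^{9/8}$. Their drift is at most $C\beta^{-1}\la p1_{A_t},\mc p\ra+L^Ch^{5/4}$. Bound the scalar product either by Lemma~\ref{nash}(i) or by $Ch\,c_x(A_t)$. The drift is then at most
\[
Ch\min(\beta^{1/2},e^{-ct})+L^Ch^{5/4},
\]
and its time integral is $o_\lambda(1)h$.

\emph{Proof of (c).} Let $j,j'\in A$ with $|j-j'|\ge\Xi^{3/4}R$. Close $A'=A\setminus\{j,j'\}$ in order of distance from $j$. Put $s=\Xi^{1/2}R$, let $U_k$ be the part of $A'$ within $ks$ of $j$, and let $\phi_k$ be the value of $c_j(A'\setminus U_k)$ once $U_k$ is closed.

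By (a), applied to the set already closed, the flux condition holds at every step except with probability $e^{-\Xi}$. When it holds, closing $z$ lowers the conditional mean of the flux from $j$ to $A'$ by at least $c\,c_{jz}$. Otherwise it does not raise it. Each $c_{jz}$ is a submartingale until $z$ is closed. By \eqref{weg} and (A1), after closing $U_k$ the mean flux from $j$ to distances beyond $(k+1)s$ is at most $\exp(-\Xi^{1/4})$. Therefore
\[
\E\phi_{k+1}\le(1-c)\E\phi_k+2\exp(-\Xi^{1/4}).
\]
Take $k=\lfloor\Xi^{1/4}/2\rfloor$ and use \eqref{weg} for the rest of $A'$. The resulting matrix $S''$ satisfies $\E|S''_{jj'}|^2\le\exp(-c\,\Xi^{1/4})$.

The $\{j,j'\}$ block of $\cT_A$ is the inverse of the corresponding block of $\theta^{-1}-S''$. Hence $|(\cT_A)_{jj'}|\le\|\cT_A\|^2|S''_{jj'}|$. The weights in the required norm are at most $\exp(C\Xi^{1/8})$. Markov's inequality, together with the bound $\|\cT_A\|\le e^L$ obtained from \eqref{weg}, completes the proof.
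\end{proof}

A \emph{halving step} is defined as follows. Choose $\cD$ by Lemma~\ref{select}. Tile $\Z^d$ by cubes of side $D=\Xi R$, with $\Xi=L^{100\cdot4^{2^d}}$, and treat the $2^d$ parity classes of cubes in successive \emph{passes}. In a pass, run one trial for each cube of the class, all starting from the same state. The trial closes the part $A$ of $\cD$ in its cube and is accepted if (a)--(c) hold. Close all accepted sets, and freeze all rejected ones. Lemma~\ref{glue} applies, and $(R,\Xi)$ becomes $(\Xi^{3/4}R,\Xi^{1/4})$.

For every outcome, (A3) holds with $h/2$ after the last pass. The range $R$ has grown by a factor $\prec1$, the relative error of the form is $\prec\gamma^{1/6}$, and the entries in (A4) have changed by $\prec h^{1/4}$. Given the past, the trials of a pass are independent, and each is rejected with probability at most $e^{-L/4}$.

\subsection{Removing frozen terminals}

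Assume (A1)--(A3) with $h=e^{-K}$, and put $D=RL^{10}$ and $\tau=h^{1/100}$. Join two frozen terminals if their distance is at most $D$. Let $B$ be a component with $|B|\le n$. For $x\notin B$ define
\[
\ell_x=S_{Bx}^*\big(1+e^{-2L}-S_{BB}S_{BB}^*\big)^{-1}S_{Bx}.
\]
The \emph{cleaning trial} for $B$ closes, one at a time, terminals with $\ell_x>\tau$, updating $S$ after each. It is rejected if more than $\tau^{-3}$ steps are needed. Otherwise, having closed a set $P$, it closes $B$, and is accepted if $\|\cT_B\|\le e^L$ in this last operation.

\begin{lemma}\label{clean}
All points of $P$ are active and lie within $D/10$ of $B$. The first part of the trial fails with conditional probability at most $2^{-L}$. On acceptance, with $A=P\cup B$, we have $\|\cT_A\|_{LD}\le e^{2L}$, each remaining row of $S$ changes by at most $C\tau^{1/2}$ in $\ell^2$, and $|\cE'-\cE_{T\setminus A}|\prec\tau^{1/6}N$.
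\end{lemma}

\begin{proof}
Suppose inductively that $P$ is active and $|P|\le\tau^{-3}$. By (A1) and (A3), $\|S^\circ_{PP}\|_{RL^5}\le C|P|h^{1/4}\ll\beta$. Hence $\|\cT_P\|_{RL^5}\prec1$, and the current matrix $S$ has norm at most $e^{2L}$ at range $RL^5$. So $\ell_x$ is negligible beyond distance $D/10$ from $B$, and the next point is again active. Closing $P$ changes each row outside $B$ by a vector of squared norm $\prec|P|h^{1/2}\le\tau^{47}$.

Put $r^2=1+e^{-2L}$ and
\[
F=-\log\det(r^2-S_{BB}S_{BB}^*)=-\log\det\begin{pmatrix}r&S_{BB}\\S_{BB}^*&r\end{pmatrix}\in[-n,2nL].
\]
Closing $x$ adds $wS_{Bx}S_{Bx}^t$ to $S_{BB}$. By the rank-two determinant formula and the symmetry of $S$, the determinant is multiplied by $|1+wt|^2-r^2\ell_x^2|w|^2$, where $t$ does not depend on $\theta_x$ and $|t|\le r\ell_x\le2$. This factor is positive for $|\theta_x|\le1$, so $\E\log|1+wt|=0$. Since $|w|\ge\frac12$, the mean increment of $F$ is at least $\ell_x^2/16$. From any intermediate state, the expected number of further steps is thus at most $48nL\tau^{-2}$. Markov's inequality, applied $L$ times, gives the probability bound.

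After closing $P$, put $U=S_{B,T\setminus A}$, so that $UU^*=1-S_{BB}S_{BB}^*$. Closing $B$ adds $U^t\cT_BU$, which has norm at most $2$. On acceptance,
\[
\|U^t\cT_B(UU^*+e^{-2L})^{1/2}\|^2\le4+1 ,
\]
so row $x$ changes by at most $(5\ell_x)^{1/2}$. Block inversion gives $\|\cT_A\|\prec e^L$, and hence the weighted bound.

Let $\cE^-$ be the original form with all edges at $A$ deleted. Then $\cE^-\le\cE_{T\setminus A}\le\cE^-+\sum_xc_x(A)f_x^2$. Since $\cE(f)=\frac12\|[S,f]\|_{\rm HS}^2$, we also have $|\cE'(f)^{1/2}-\cE^-(f)^{1/2}|^2\le C\sum_xd_xf_x^2$, where $d_x$ is the squared change of row $x$. Split both $c_x(A)$ and $d_x$ into contributions of $P$ and of $B$. The former have maximum $\prec\tau^{47}$ and sum $O(\tau^{-3})$. The latter have maximum $O(\tau)$ and sum $O(n)$. Both are negligible on frozen terminals outside $B$. Now apply \eqref{sob}.
\end{proof}

\subsection{The construction}

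Start from Proposition~\ref{init}, with the isolated terminals active. Epoch $i$ begins with (A1)--(A3), where $h=e^{-K}$ and $R\le e^{K^2}$. It has three parts.
\begin{enumerate}
\item Run the cleaning trials of all components with at most $n$ points, and glue the accepted ones. Let $F_i$ be the frozen set afterwards. By Lemma~\ref{clean} and the triangle inequality in $\ell^4$, (A3) now holds with $h=\tau$.
\item Freeze all terminals within $L^{11}D$ of $F_i$. With $\gamma=\tau^{1/3}$, (A4) now holds with $\gamma/4$.
\item Perform halving steps until $h\le e^{-K^3}$.
\end{enumerate}
An epoch has $O(K^3)$ passes. The increments in Lemma~\ref{glue}(i) and in (A4) therefore stay within the allowed bounds. At its end $R\le e^{K^4}=\exp(K_{i+1}^{4/3})$. The errors in (A2) sum over all epochs to at most $e^{-cK_0}\ll\beta$. So the conditions persist for every outcome.

\begin{prop}\label{rare}
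Let $\Delta_i=e^{2K_i^2}$. If $x_1,\dots,x_k$ have mutual distances at least $10\Delta_i$, and distance at least $\Delta_i$ from $\Lambda^c$, then $\PP(x_1,\dots,x_k\in F_i)\le\exp(-kK_i^{12})$.
\end{prop}

\begin{proof}
We first bound the probability that $k'$ specified points belong to components whose cleaning trials are rejected in epoch $i$. Some care is needed, because their phases may have been inspected earlier. Fix the components and the heights of their points. There are at most $(C\Delta_i^d)^{nk'}\le e^{k'L/10}$ choices.

Forbid the phases of these points, and also $\zeta_x$ for those of height $\lambda$. Modify the construction so that any earlier trial about to inspect a forbidden variable is rejected at once. On the event under consideration, all such trials were rejected anyway, so the two constructions agree. In the modified one, the forbidden phases are still independent and uniform. Lemma~\ref{clean} and \eqref{weg} therefore give the bound $e^{-k'L/4}$.

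For $i=0$, a point of $F_0$ is either of this type or has more than $n$ frozen terminals within distance $nD$. Proposition~\ref{init}(c) gives the claim.

For the induction step, a point $x\in F_{i+1}$ falls into one of three cases:
\begin{itemize}
\item its cleaning trial was rejected;
\item a trial of a halving step of epoch $i$ was rejected within $\Delta_{i+1}$ of $x$;
\item more than $\exp(K_i^{9/4})$ sites within $\Delta_{i+1}/2$ of $x$ lie within $\Delta_i$ of $F_i$.
\end{itemize}
In the last case, $F_i$ contains $\lceil K_i^{25}\rceil$ points near $x$ that are $10\Delta_i$-separated. At least $k/3$ of the given points fall into the same case. The first two cases cost at most $e^{-kL_i/15}$, where $L_i=\exp(K_i^{4/5})$. By induction, the third costs at most $(C\Delta_{i+1}^de^{-K_i^{12}})^{kK_i^{25}/3}$. Even after multiplication by $3\cdot2^k$, these bounds are below $\exp(-kK_i^{36})$.
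\end{proof}

\section{Applications to the Lloyd model}\label{s4}

\subsection{A conservation law}

For a finite set $\cU\subset T$, let $\Gamma^\cU$ be the inverse of $(\ma-\mc)_{\cU\cU}$. For a vector $u$ put
\[
p=|u|^21_\cU,\qquad Z^\cU(u)=2\la p,\Gamma^\cU p\ra-\sum_zp_z^2/a_z .
\]
Then $\sum p_z^2/a_z\le\la p,\Gamma^\cU p\ra\le Z^\cU\le C\beta^{-1}\|p\|_1^2$ if $\cU$ consists of terminals of height $\beta$. Let $u$ evolve by \eqref{lin}, and put $W(u)=\sum_jp_j^2/a_j$, each term being evaluated just before $j$ is closed. We use the random order from the proof of Lemma~\ref{thin}.

\begin{lemma}\label{cons}
In the setting of Lemma~\ref{thin}, put $\epsilon=\gamma^{1/6}$. Let $\cU\supset A$ consist of terminals of height $\beta$ with $\Gamma_{zz}-1/a_z\prec\epsilon$. Then w.o.p.
\[
|Z^\cU_{\rm after}+W-Z^\cU_{\rm before}|\prec\epsilon^{1/4}Z^\cU_{\rm before}.
\]
For each $z\in\cU$, w.o.p.\ the change of $u_z$ stays $\prec(\epsilon Z^\cU_{\rm before})^{1/4}$.
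\end{lemma}

\begin{proof}
Stop as in Lemma~\ref{thin}, and also if $Z^\cU$ doubles. Under traces, $\Gamma_{zz}$ is unchanged and $a_z$ decreases, while $a_z\ge1/\Gamma_{zz}$. By the form estimate of that lemma, the hypothesis on $\Gamma_{zz}$ persists, and each $a_z$, $z\in\cU$, stays within a factor $1+L^C\epsilon$ of its initial value.

In this proof all matrices are restricted to the current set $\cU$, and $\Gamma$ means $\Gamma^\cU$. Put
\[
f=\Gamma p,\quad Y=\la p,f\ra=\cE(f),\quad\nu=p/a,\quad\xi^j_z=S^\circ_{jz}\bar u_z,\quad[\xi]=\|\mc\,\ma^{-1}\xi\|_\Gamma .
\]
The identity $\Gamma=\ma^{-1}+\Gamma\mc\,\ma^{-1}$ gives
\begin{equation}\label{split}
\big|\|\xi\|_\Gamma^2-\la\xi,\ma^{-1}\xi\ra\big|\le\|\xi\|_\Gamma[\xi],\qquad|\la\xi,f-\nu\ra|\le Y^{1/2}[\xi].
\end{equation}

\paragraph{Step 1.} We claim that
\begin{equation}\label{level}
\sum_jp_j[\xi^j]^2\prec\epsilon^{1/2}Y .
\end{equation}
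The form $[\cdot]^2$ has the positive semidefinite kernel $k=\ma^{-1}\mc\Gamma\mc\,\ma^{-1}$. Its entries satisfy $0\le k_{zz'}\le\Gamma_{zz'}$ and $k_{zz}=\Gamma_{zz}-1/a_z\prec\epsilon$. Group the $j$ by dyadic levels $t<f_j\le2t$. Split $\xi^j=\xi^j_-+\xi^j_+$ according to whether $f_z\le\epsilon^{1/2}t$ or not, and split $p=p_-+p_+$ in the same way. By the maximum principle, $\Gamma p_-\le\epsilon^{1/2}t$ everywhere. The Cauchy--Schwarz inequality gives
\[
[\xi^j_-]^2\le\sum_{z,z'}c_{jz}\Gamma_{zz'}(p_-)_{z'}\le\epsilon^{1/2}f_j .
\]
These terms contribute at most $\epsilon^{1/2}Y$ to \eqref{level}. For the other part, write $k$ as a Gram matrix and use $\|S^\circ\|\le2$ to get $\sum_j[\xi^j_+]^2\le4\sum_z(p_+)_zk_{zz}$. Since $p_j\le f_j\le2t$, the total contribution is
\[
\prec\epsilon\sum_tt\sum_zp_z1\{f_z>\epsilon^{1/2}t\}\le2\epsilon^{1/2}Y .
\]

\paragraph{Step 2.} Close $j$. Then $p'_z=p_z+p_jc_{jz}/a_j+\dot p_z$, where
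\[
\dot p=2\re(wu_j\xi^j)+(|w|^2-a_j^{-1})p_jc_{j\cdot}
\]
has mean zero. For the trace network, the charge $p'-\dot p$ has the same potential $f$ and has energy $Y-p_j^2/a_j$. The variational formula for the energy gives the exact identity
\[
Y'=Y-p_j^2/a_j+2\la\dot p,f\ra-\delta_j(f,f)+\|\dot p-\delta_jf\|_{\Gamma'}^2 .
\]
By \eqref{star} and \eqref{small}, $\Gamma'$ agrees with $\Gamma$ up to a factor $1+L^C\epsilon$, and
\[
\|\dot p-\delta_jf-2\re(wu_j\xi^j)\|_\Gamma^2\prec\epsilon\,(p_j^2+e_j(f)).
\]
The right side sums to $\prec\epsilon Y$. Moreover $\E\|2\re(wu_j\xi^j)\|_\Gamma^2=2\nu_j\|\xi^j\|_\Gamma^2$, and $\la\xi^j,\ma^{-1}\xi^j\ra=(\mc\nu)_j$. Write $Y_j=Y'-Y+p_j^2/a_j$. Then \eqref{split} and \eqref{level} yield
\[
\sum_j|\E Y_j-2\nu_j(\mc\nu)_j|\prec\epsilon^{1/4}Y,\qquad\sum_j\sup_{\theta_j}Y_j^2\prec\epsilon^{1/2}Y^2 .
\]
For the second bound, the term $u_j\la\xi^j,\nu\ra$ is controlled by Lemma~\ref{four}, and $u_j\la\xi^j,f-\nu\ra$ by \eqref{split} and \eqref{level}. All other terms have maximum $\prec\epsilon^{1/2}Y$ and sum $\prec Y$.

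\paragraph{Step 3.} In $\sum p_z^2/a_z$, keep the $a_z$ fixed at their initial values. The relative error is $\prec\epsilon$. By Lemma~\ref{four}, the increment of this sum is $-p_j^2/a_j+X_j$. Here $X_j$ obeys the same two bounds as $Y_j$, with $4\nu_j(\mc\nu)_j$ in place of $2\nu_j(\mc\nu)_j$. The increment of $Z^\cU+W$ is $2Y_j-X_j$, so the main drift terms cancel. Freedman's inequality proves the first claim. The second follows because the quadratic variation of $u_z$ has rate $\prec\sum_jp_jc_{jz}\le\gamma^{1/2}\|p\|_2$.
\end{proof}

\subsection{From networks to the Lloyd model}

Fix an epoch $i$, with parameter $K$, and consider the state after its second part. We say \emph{typically} for ``outside an event of probability $O(e^{-K^{10}})$''. The cube $\Lambda$ will be as large as needed. By Proposition~\ref{rare}, typically no terminal within $2\exp(K_{i'}^7)$ of the origin is frozen after the first part of epoch $i'$ and before its end, for any $i'\ge i$.

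For a site $v$ put $u^v=b^{1/2}G\delta_v$ and $p^v=|u^v|^2$, so that $\|p^v\|_1=\im G_{vv}$. Closing $j$ changes $G_{xy}$ by $2iw\,u^x_ju^y_j$. These increments form a martingale with predictable variation
\begin{equation}\label{qv}
4\sum_jp^x_jp^y_j/a_j\le4W(u^x)^{1/2}W(u^y)^{1/2}.
\end{equation}
Write $Z=Z^\cA$. We need three observations.

\paragraph{Closing a prescribed set.}
Let $U\subset\cA$ lie within $\exp(3K^{9/2})$ of the origin. Perform halving steps with $U$ as the active set, until at most one point is left, and close that point by Lemma~\ref{thin}. This takes $O(K^{9/2})$ steps, so $R$ stays below $\exp(K^{11/2})$. Typically no trial is rejected; otherwise we abort. For $z\in\cA$,
\[
h_z(T)\le\Gamma_{zz}-1/a_z=a_z^{-2}\|c_{z\cdot}\|_\Gamma^2 .
\]
Initially this is $\prec\gamma^{1/3}$ by \eqref{small}. It stays $\prec\gamma^{1/6}$ by the form estimates. Hence Lemma~\ref{cons} applies to each pass, both with $\cU=\cA$ and with $\cU=U$. It gives
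\begin{equation}\label{presc}
W=Z^U_{\rm before}+O(e^{-cK})Z_{\rm before},\qquad Z_{\rm after}+W=(1+O(e^{-cK}))Z_{\rm before}.
\end{equation}
Afterwards $\cA\setminus U$ satisfies (A3) with $h=\gamma^{1/7}$, and (A4) with the new parameter $h^{1/3}$. The frozen terminals are so far away that their entries have changed negligibly. We may thus perform this operation a bounded number of times and then resume the epoch. The proof of Proposition~\ref{rare} is unaffected.

\paragraph{The later epochs.}
Let $|v|\le\exp(3K^{9/2})$. In each later pass, of epoch $i'$, apply Lemma~\ref{cons} to the union of the trials within $\exp(K_{i'}^7)$ of the origin. By Lemma~\ref{glue}, all other operations typically change $u^v$, and the entries of $G$ near the origin, only negligibly. They increase the energy by factors with summable errors, and freezing decreases $\Gamma^\cA$. Therefore, typically,
\begin{equation}\label{future}
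W(u^v)\le2Z(u^v)+e^{-cL},
\end{equation}
where $W$ is now summed over all those later closings near the origin.

\paragraph{Removing the frozen terminals.}
Given a state, let $G^\natural(\eta)$ be the resolvent at energy $E+i\eta$ after all frozen terminals in $\Lambda$ have been closed. After an abort, we close all of $\Lambda$. This configuration can be reached from $\omega\equiv i\lambda$ by predictably revealing one variable at a time, with no rejections. Hence bounded holomorphic functions of the configuration are martingales along the way. For real $\xi$, the number $-i\la\xi,G\xi\ra$ has nonnegative real part. Applying the mean value property to its $s$-th power gives
\begin{equation}\label{frac}
\E|G^\natural_{xy}(\eta)|^s\le C_s,\qquad\E|G(x,y;E+i\eta)|^s\le C_s\qquad(0<s<1),
\end{equation}
uniformly for small $\eta$. If $\chi$ is the indicator of a ball that contains $x,y$ and no frozen terminal, then
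\begin{equation}\label{shield}
G^\natural_{xy}(\eta)-G_{xy}=\big(G^\natural(\eta)(i\eta\chi+[\Delta,\chi])G\big)_{xy}.
\end{equation}
By (A1) and \eqref{frac}, $G^\natural(0)-G$ is typically negligible near the origin.

Now stop at the end of a late epoch $i_*$. At most one active terminal lies within distance $K_{i_*}$ of the origin, and we close it too. For a finite set $X$, the contraction $(1-iG^\natural_{XX}(\eta))^{-1}$ is the conditional expectation of the same expression for $H$, given the revealed variables. For almost every $E$ we may let $\eta\downarrow0$. The revealed variables include all those in a growing ball. Thus $G^\natural_{XX}(0)$ converges in probability to $G(\cdot,\cdot;E+i0)$ on $X$ as $i_*\to\infty$ and $\Lambda\uparrow\Z^d$. All estimates below are uniform in $i_*$ and pass to this limit.

\subsection{Absolutely continuous spectrum}

Take $i=0$. By Proposition~\ref{init}(b) and Lemma~\ref{clean}, there is typically an active terminal $v$ with $|v|\le R_0$. It satisfies $\phi:=\im G_{vv}\ge a_v/(4\beta)\ge c$. By \eqref{qv} and \eqref{future}, the final value of $\im G_{vv}$ typically equals $\phi$ plus a negligible error plus a stopped martingale of variance at most $C\phi^2/\beta$. By the Paley--Zygmund inequality, it exceeds $\phi/3$ with probability at least $c\beta-Ce^{-K_0^{10}}>0$. Translation invariance gives $\PP(\Phi_0>0)>0$ for almost every $E\in I$.

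We use the following facts from \cite[Corollaries 1.1.1 and 1.1.3]{JL}, as in \cite[Appendix B]{JL2}. They hold for independent, absolutely continuous potentials on $\Z^d$. Almost surely, the spectral measure of each $\delta_x$ belongs to the spectral measure class of $H$. The essential support of its absolutely continuous part is deterministic, and the singular part almost surely vanishes on any fixed representative of this support.

Hence the spectrum in $I$ is purely absolutely continuous, and for almost every $E\in I$,
\begin{equation}\label{ac}
\Phi_x>0\ \text{almost surely},\qquad\E\Phi_x=m .
\end{equation}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

Let $|x|$ be large, and choose $i\ge1$ with $K^{3/2}\le\log|x|\le K^{9/2}$. Then $R$ and $L$ are $|x|^{o(1)}$, and atypical events have probability smaller than any power of $1/|x|$. Fix a small $\delta>0$, and then take $\lambda$ small.

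\paragraph{Step 1: closing a ball.}
Let $p\ge0$ be supported within $3r/2$ of a site, and let $U$ be the set of terminals within $2r$ of it. Sweeping $p$ off $U$ gives $p'=p-(\ma-\mc)\Gamma^Up\ge0$. This charge has the same mass, vanishes on $U$, and satisfies
\[
\|p\|_\Gamma^2-\la p,\Gamma^Up\ra=\la p,\Gamma p'\ra=\|p'\|_\Gamma^2 .
\]
For large $r$, Lemma~\ref{nash}(ii) therefore gives
\begin{equation}\label{sweep}
\la p,(\Gamma-\Gamma^U)p\ra\le Cg(r)\|p\|_1^2+o_\lambda(1)\la p,\Gamma^Up\ra .
\end{equation}

Let $v\in\{0,x\}$ and $r_k=2^kRL^{10}$. Let $Z_k$ and $\phi_k=\phi^v_k$ be the values of $Z(u^v)$ and $\im G_{vv}$ after closing the terminals within $r_k$ of $v$. The index $0$ refers to the state before any closing. Let $l$ be the last index with $r_l\le\delta|x|$.

By \eqref{close}, \eqref{weg} and (A1), the vector $u^v$ at stage $k$ is typically negligible beyond $3r_k/2$. Stage $k$ can be reached by closing a single prescribed set, and stage $k+1$ by closing a second one. So \eqref{presc} and \eqref{sweep} give, typically,
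\begin{equation}\label{rec}
Z_{k+1}\le Cg(r_k)\phi_k^2+o_\lambda(1)Z_k+e^{-cL}.
\end{equation}
By \eqref{qv}, \eqref{presc} and Freedman's inequality, $|\phi_{k'}-\phi_k|\prec Z_k^{1/2}$ for $k'>k$. In particular $\phi_k\prec\phi_0$, and then \eqref{rec} gives $Z_k\prec2^{-k}(1+\phi_0)^2$. For $k\ge l/2$ it follows that
\[
\phi_k\le\tilde\phi^v:=\phi_l^v+|x|^{-1/5}(1+\phi_0^v).
\]
Iterating \eqref{rec} once more, starting from $k=\lceil l/2\rceil$, we obtain
\begin{equation}\label{ball}
Z_{l-1}+Z_l\le C\delta^{2-d}g(x)(\tilde\phi^v)^2 .
\end{equation}
At stage $l-1$, the vector $u^v$ was negligible on the terminals that survive stage $l$. By the second claim of Lemma~\ref{cons}, at stage $l$ we therefore have
\begin{equation}\label{lind}
\|p^v\|_\infty\le e^{-cK}g(x)^{1/2}\tilde\phi^v .
\end{equation}

\paragraph{Step 2: the quadratic variation.}
Close both balls of radius $r_l$. By Lemma~\ref{glue}(ii), typically $G_{0x}$ is negligible, and closing either ball has negligible effect on the vector from the other. Thus \eqref{ball} and \eqref{lind} remain valid, and $u^0,u^x$ have disjoint supports up to negligible errors.

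Next close the set $U$ of all terminals within $|x|^2$ of the origin. Put $\hat u^v=u^v/(\tilde\phi^v)^{1/2}$ and $\hat p^v=|\hat u^v|^2$. Apply \eqref{presc} to $\hat u^0$, to $\hat u^x$, and to $\hat u^0+\varsigma\hat u^x$ for the three cube roots of unity $\varsigma$. Up to negligible errors,
\begin{align*}
\tfrac13\sum_\varsigma W(\hat u^0+\varsigma\hat u^x)&=W(\hat u^0)+W(\hat u^x)+4\sum_j\hat p^0_j\hat p^x_j/a_j,\\
Z^U(\hat u^0+\varsigma\hat u^x)&=Z^U(\hat u^0)+Z^U(\hat u^x)+4\la\hat p^0,\Gamma^U\hat p^x\ra .
\end{align*}
Replace $\Gamma^U$ by $\Gamma$ using \eqref{sweep}, and then by $g$ using Lemma~\ref{nash}(ii). By \eqref{ball}, the predictable variation \eqref{qv} of $G_{0x}$ during this operation is typically
\begin{equation}\label{var}
4g(x)\big(\phi_l^0\phi_l^x+O(\delta)\,\tilde\phi^0\tilde\phi^x\big),
\end{equation}
provided that $o_\lambda(1)\delta^{2-d}\le\delta$. By \eqref{presc} and \eqref{sweep}, we end with $Z(u^v)\le\delta g(x)(\tilde\phi^v)^2$. So \eqref{future} shows that \eqref{var} also describes the variation including all later epochs.

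\paragraph{Step 3: the limit law.}
The final value of $\im G_{vv}$ differs from $\phi^v_l$ by a martingale of variation $O(g(x))(\tilde\phi^v)^2$, with a constant depending on $\delta$. The variables $\phi_0^v,\phi_l^v$ are tight by \eqref{frac}. With \eqref{ac}, both $\phi^v_l/\Phi_v$ and $\tilde\phi^v/\Phi_v$ tend to $1$ in probability as $|x|\to\infty$.

By Lemma~\ref{cons}, \eqref{lind} persists while $U$ is closed. Hence the jumps of $G_{0x}$ are $o((g(x)\tilde\phi^0\tilde\phi^x)^{1/2})$. Their real and imaginary parts are uncorrelated and have equal variance, since $\E w^2=0$. Condition on the state in which the two balls are closed. Stop the martingale when its variation reaches $(1-C\delta)4g(x)\phi^0_l\phi^x_l$. The martingale central limit theorem applies to the stopped part, and by \eqref{var} the rest has relative variance $O(\delta)$. This proves the Gaussian approximation in Theorem~\ref{T2}. It holds also for the value of $G_{0x}$ just after $U$ is closed.

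\paragraph{Step 4: the upper bound.}
We first show that for every $Q'$, uniformly for almost every $E\in I$ and for large $|x|$,
\begin{equation}\label{trunc}
\E\min\big(|G(0,x;E+i0)|^2,|x|^{Q'}\big)\le(1+C\delta)\,4m^2g(x).
\end{equation}
Consider the state before the balls are closed. Let $\Omega$ be the event that no frozen terminal is within $2e^{K^7}$ of the origin, that $G^\natural-G$ is negligible on $\{0,x\}$, and that $|G_{00}|,|G_{xx}|\le|x|^{Q''}$. For large $Q''$, \eqref{frac} shows that $\Omega^c$ contributes $o(g(x))$ to \eqref{trunc}. The event $\Omega$ does not involve active phases.

Given this state, $\phi_l^0$ and $\phi^x_l$ are independent, with means $\phi^0_0$ and $\phi^x_0$. Stop the martingale just before its predictable variation exceeds the bound in \eqref{var}. It then suffices to show that $\E[\phi_0^0\phi_0^x;\Omega]\le m^2+o(1)$.

Put $\kappa=|x|^{-3Q''}$ and $\hat G=G_{XX}(1-i\kappa G_{XX})^{-1}$ for $X=\{0,x\}$. Along the revealing process that leads to $G^\natural$, the matrix $\hat G$ is a martingale bounded by $1/\kappa$. The product $\hat G_{00}\hat G_{xx}$ is also a martingale, being holomorphic. Each increment of $\hat G$ is symmetric and of rank one, so $|\Delta\hat G_{00}||\Delta\hat G_{xx}|=|\Delta\hat G_{0x}|^2$. Consequently, at the end of the process,
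\[
\E[\im\hat G_{00}\im\hat G_{xx}]\le m^2+o(1)+\tfrac12\E|\hat G_{0x}|^2=m^2+o(1),
\]
since $G^\natural_{0x}$ is typically negligible. On $\Omega$ we have $\im\hat G_{vv}=\phi_0^v+o(1)$, and $\E\im\hat G_{vv}=m+o(1)$. This proves \eqref{trunc}.

H\"older's inequality, \eqref{trunc} and \eqref{frac} give the upper bound on the fractional moments. Step 3 gives the lower bound. Theorem~\ref{T2} is proved.

For Theorem~\ref{T1}(i), the Combes--Thomas estimate covers $\eta\ge|x|^{-1/2}$. For smaller $\eta$, use \eqref{trunc} on a slightly larger interval $I'$, and put $s=1/(2d)$. The function $|G(0,x;z)|^s$ is bounded by the Poisson integral of its boundary values. Split this integral into three parts, and estimate each in $L^{2/s}(\PP)$.

Energies outside $I'$ contribute $O(\eta)=o(g(x)^{s/2})$, by the weak $L^1$ bound for Borel transforms. Energies in $I'$ with $|G|^2\le|x|^{Q'}$ contribute at most $((1+C\delta)4m^2g(x))^{s/2}$, by \eqref{trunc}, Minkowski's inequality and the continuity of $m^2/\sigma$ in $E$. The last part has mean $O(|x|^{-Q'/6})$ by \eqref{frac}. We may truncate it at $\eta^{-s}\le|x|^{Qs}$, so it is $o(g(x)^{s/2})$ when $Q'$ is large.

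\paragraph{Step 5: the lower bound.}
Consider the state just after $U$ is closed. Jensen's inequality gives $\E|G(0,x;E+i\eta)|^2\ge\E|G^\natural_{0x}(\eta)|^2$. Apply \eqref{shield} with a ball of radius $r=2|x|^2$. The boundary term is typically negligible, by \eqref{close}, \eqref{weg} and (A1) for the state before the closings. By \eqref{frac}, the entries in the other term are all at most $r^{3d}$ with probability tending to one. For $\eta\le|x|^{-15d}$ we conclude that $G^\natural_{0x}(\eta)-G_{0x}=o(g(x)^{1/2})$ in probability.

By Step 3, $G_{0x}/(4g(x))^{1/2}$ is approximately $(\Phi_0\Phi_x)^{1/2}$ times an independent standard complex Gaussian. Since the potential is mixing, $\Phi_0$ and $\Phi_x$ become independent as $|x|\to\infty$. Fatou's lemma and \eqref{ac} give the lower bound $(1-C\delta^{1/2})4m^2g(x)$. Choosing $\delta$ small completes the proof of Theorem~\ref{T1}.\qed

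\subsection{Proof of Corollary \ref{C}}

Put $F(E,\eta)=\eta^2\sum_x|x|^2\E|G(0,x;E+i\eta)|^2$. Lemma~\ref{key} remains valid if each site carries two terminals, of heights $\lambda$ and $\eta$. Close the terminals of the first kind. For fixed $f$, \eqref{star} shows that $\cE(f)$ is a supermartingale. Taking slowly varying $f$ and using Fatou's lemma, we get
\[
F(E,\eta)\le(\lambda+\eta)^2\sum_x|x|^2\big|(-\Delta-E-i(\lambda+\eta))^{-1}(0,x)\big|^2 .
\]
By Plancherel's theorem, $\int F\,dE\le\pi d/\lambda$.

For the lower bound, the Ward identity gives $\eta\sum_x\E|G(0,x;E+i\eta)|^2\to m$. The random sum $\eta\sum|G|^2$ over $|x|\le\eta^{-1/(10d)}$ tends to zero in probability by \eqref{frac}. It is bounded by $\im G(0,0;E+i\eta)$, which is uniformly integrable by \eqref{ac} and Scheff\'e's lemma. So it tends to zero in mean. By Theorem~\ref{T1}(i), the other sites with $|x|\le\delta(\lambda\eta)^{-1/2}$ contribute at most $C\delta^2$. Hence $\liminf_{\eta\downarrow0}F\ge c/\lambda$ for almost every $E\in I$.

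The averaged velocity autocorrelation is positive definite. Let $\Sigma$ be its spectral measure. Then
\[
M(t)=\int\frac{4\sin^2(\vartheta t/2)}{\vartheta^2}\,\Sigma(d\vartheta),\qquad\int\frac{2\eta}{4\eta^2+\vartheta^2}\,\Sigma(d\vartheta)=\frac1\pi\int F(E,\eta)\,dE\asymp\frac1\lambda
\]
for small $\eta$. The choice $\eta=1/t$ gives $M(t)\le Ct/\lambda$. For $\eta=\delta/t$, the region $|\vartheta|>1/t$ contributes at most $C\delta/\lambda$ to the second integral. For small $\delta$ this forces $\Sigma([-1/t,1/t])\ge c/(\lambda t)$, and so $M(t)\ge ct/\lambda$.\qed

\appendix
\section{The initial scale}\label{app}

\subsection{The free resolvent}

\begin{lemma}\label{free}
The following hold uniformly for $E\in I$ and small $\lambda$. For every $s$, $|G^0(x)|\le C_s\Psi_s(x)$. There are continuous positive functions $\alpha_1,\alpha_2$ of $E$ and $x/|x|$ such that
\[
|G^0(x)|^2=|x|^{1-d}\big(\alpha_1e^{-\alpha_2\lambda|x|}+O(1/|x|)\big).
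\]
For every set $B$ of at most $d$ sites, the matrix $(\im G^0(x-y))_{x,y\in B}$ is at least $c$.
\end{lemma}

\begin{proof}
The symbol $e(k)=2\sum(1-\cos k_i)$ has positive definite Hessian on $\{e<2\}$. Insert a smooth energy cutoff $\chi$, supported in $(0,2)$ and equal to one near $I$. Up to a rapidly decaying term,
\[
G^0(x)=i\int_0^\infty dt\int\frac{dk}{(2\pi)^d}\,\chi(e(k))\,e^{ik\cdot x+it(E-e(k))-\lambda t}.
\]
Times not comparable to $|x|$ contribute another rapidly decaying term. In the variables $(k,t/|x|)$, the phase has a unique critical point, and it is nondegenerate. The amplitude and its derivatives are $O(e^{-c\lambda|x|})$. Stationary phase gives the first two claims.

Suppose the last claim fails along a sequence with $\lambda\to0$. Pass to a subsequence along which $E$ converges and each difference of sites is constant or divergent. The limit matrix is block diagonal. Each block is a Gram matrix of at most $d$ distinct exponentials on the convex surface $\{e=E\}$. The modulus of a linear combination of them is constant along some direction. If the combination vanishes on the surface, it therefore vanishes on an open set, and is trivial. So the limit is positive definite, a contradiction.
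\end{proof}

\subsection{Proof of Proposition \ref{init}}

Write $K=K_0$, $r=e^{2K}=\lambda^{-o(1)}$ and $\Psi=\Psi_{1000d^2}$. We use
\[
\lambda\sum_x\Psi(x)^2\le C,\qquad\Psi(x-j)\Psi(j-y)\le C\Psi(x-y)\big(\Psi(x-j)+\Psi(j-y)\big).
\]
Tile $\Z^d$ by boxes of side $\lceil R_0\rceil$, and take $\Lambda$ to be a union of boxes. For a box $q$, let $\hat q$ be the union of $q$ and its $3^d-1$ neighbours. Let $G^q$ be the resolvent for the configuration equal to $\omega$ on $\hat q$ and to $i\lambda$ elsewhere. Call $\omega$ \emph{regular} if (b) holds and, for every $q$ and $x,y\in\hat q$,
\[
|G^q_{xy}|\le\lambda^{-1}\Psi(x-y),\qquad|G^q_{xy}-G^0(x-y)|\le\beta^{1/4}\Psi(x-y)\ \text{ if }x,y\in T.
\]
Regularity implies (a). Indeed, put $P_{xy}=G^{q(y)}_{xy}1\{|x-y|\le R_0/2\}$, where $q(y)$ is the box of $y$. Then $(-\Delta-E-\omega)P-1$ has range at most $R_0$ and entries at most $\lambda^{200d}$. A Neumann series gives $\|G-P\|_{R_0}\le\lambda^{100d}$.

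Start from the regular configuration $\omega\equiv i\lambda$, and go through the boxes of $\Lambda$ twice. In the first round, propose to replace $i\lambda$ by $\zeta$ in the box. Then join terminals at distance at most $r$, and call a component \emph{small} if it has between $2$ and $d$ points. In the second round, propose to close the small components whose first point lies in the box. Accept a proposal exactly when it preserves regularity.

The configuration on $\hat q$ is determined by the variables and the decisions in boundedly many boxes. So it suffices to bound the probability of irregularity at $q$ for each fixed pattern of decisions.

\paragraph{Counting terminals.}
The set $\Pi=\{x:\im\zeta_x=\beta\}$ is Bernoulli with density $\lambda/\beta$. We claim that, near $q$, the following hold outside an event of probability $e^{-K^{20}}$:
\begin{enumerate}
\item[(1)] condition (b) holds after the first round, with $\beta/2$ in its first inequality;
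\item[(2)] each ball of radius $2dr$ contains at most $K^{20}$ points of $\Pi$;
\item[(3)] for each $x$, the sum of $\Psi(x-j)^2$ over non-isolated $j\in\Pi\cap\hat q$ with $|j-x|\ge r/2$ is at most $\beta$.
\end{enumerate}
The first two are Chernoff bounds. For (3), give each close pair of points of $\Pi$ the sum of the weights of its endpoints. Each weight is at most $Cr^{-2}$, and the expected total is $\lambda^{1-o(1)}$. By (2), the pairs split into $2K^{20}$ families of disjoint pairs. Disjoint pairs occur independently. Summing over such families, the maximal weight $X$ of a family satisfies
\[
\E e^{tX}\le\prod_{\text{pairs}}\Big(1+(\lambda/\beta)^2(e^{t\cdot\text{weight}}-1)\Big)\le2\qquad\text{for }t=cr^2 .
\]
This proves (3). By (2) and (3), the second round preserves (b).

\paragraph{First round.}
Stop the Brownian motions also when $|\re z|=\beta^{1/2}$. At a given site, this makes a difference with probability at most $Ce^{-c\beta^{-1/2}}$. The increments $W_j=\zeta_j-i\lambda$ then satisfy $|W_j|\le2\beta^{1/2}$ and $\E|W_j|^2\le2\lambda\beta$.

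Insert them one at a time, and stop if $|G^q_{xy}-G^0(x-y)|>\frac12\beta^{1/4}\Psi(x-y)$ for some $x,y\in\hat q$. The jump of $G^q_{xy}$ is $G^q_{xj}G^q_{jy}W_j/(1-W_jG^q_{jj})$, which has mean zero by holomorphy. In units of $\Psi(x-y)$, the jumps are $O(\beta^{1/2})$ and the total variance is $O(\beta)$. By Freedman's inequality, we stop with probability at most $e^{-cK^{25}}$.

\paragraph{Second round.}
Close the small components $B$ one at a time. Follow the pairs $x,y$ at distance at least $r/2$ from those already closed. These include all pairs of remaining terminals. As long as the bound $\beta^{1/4}\Psi$ holds, Lemma~\ref{free} gives $\im G^q_{BB}\ge c$ and $\|G^q_{BB}\|\le C$.

Closing $B$ changes $(G^q_{BB})^{-1}$ by a real matrix plus $i\beta$, so the new block is bounded as well. Hence $G^q$ changes by $G^q_{\cdot B}t_BG^q_{B\cdot}$, with $\|t_B\|\le C$ and $\E t_B=0$. In units of $\Psi(x-y)$, the jumps are $O(1/r)$, and by (3) the total variance is $O(\beta)$. Freedman's inequality applies again.

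For an arbitrary pair $x,y$, close last the at most two components within $r/2$ of $x$ or $y$. These cost a factor $r^C\ll\lambda^{-1}$. Altogether, irregularity at $q$ has probability at most $Ce^{-K^{20}}$.

\paragraph{Proof of (c).}
Suppose that none of these local bad events occurs within $2R_0e^K$ of $x$. Then each non-isolated terminal within $R_0e^K$ of $x$ belongs to a $(d+1)$-tuple in $\Pi$ of diameter at most $dr$. The expected number of such tuples is at most
\[
C(R_0e^K)^d(\lambda/\beta)^{d+1}r^{d^2}=\lambda^{3/4-o(1)}.
\]
By (2), more than $\exp(K^{3/4})$ such terminals would yield $K^{20}$ disjoint tuples. This has probability at most $\lambda^{K^{20}/2}$.\qed

\end{document}
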